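# Three sets on a sphere, and double bubbles with thick walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far apart three subsets of $\mathbb S^n$ with prescribed measures can be, in every dimension and for all measures. This is the three-set version of Lévy's concentration theorem, and it computes Gromov's separation distance $\mathrm{Sep}(\mathbb S^n;\kappa_1,\kappa_2,\kappa_3)$. The optimum is attained by intersections of pairs of caps generated by a spherical triangle. The same bound holds on manifolds with sectional curvature at least one, but it fails under the corresponding bound on Ricci curvature. As an application, we solve the double bubble problem in $\mathbb R^n$ for walls of any positive thickness.

## 1. Introduction

### 1.1. Overview

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, with normalized volume $\mu$. Following Gromov [7, Chapter 3½], its **separation distance** is
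$$
\mathrm{Sep}(M;\kappa_1,\dots,\kappa_N)=\sup\Big\{\min_{i\ne j}\operatorname{dist}(A_i,A_j):\ A_i\subset M\text{ Borel},\ \mu(A_i)\ge\kappa_i\Big\}.
$$
When $N=2$ and $M=\mathbb S^n$, the supremum is attained by two caps with antipodal centers. This is the theorem of Lévy and Schmidt on which concentration of measure rests. Gromov proved that no manifold with $\mathrm{Ric}\ge n-1$ has a larger two-set separation distance than the sphere.

To our knowledge, the sharp result has been missing already for $N=3$. The available bounds are non-sharp estimates in terms of higher eigenvalues of the Laplacian; see [3, 5, 6]. Sharp results concern two limits of the problem.

When the measures tend to zero, the sets become points, and one obtains the packing radii studied in [8]. When $\sum\kappa_i\to1$, the gaps become hypersurfaces, and one obtains the multi-bubble problem. For double bubbles this was solved in [9, 15] on $\mathbb R^n$ and in [12, 14] on $\mathbb S^n$. The cases $N\le n+2$ have recently been completed in [11, 17], and a comparison theorem under lower Ricci bounds is proved in [18].

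For two sets, concentration follows by integrating the isoperimetric inequality, because the neighborhoods of a cap are caps. This mechanism is lost for three sets: the optimal sets have corners, and taking neighborhoods rounds them off. In this paper we work directly at positive distance. Every triangle $T$ in a two-dimensional hemisphere generates a *standard triple* $(C_1,C_2,C_3)$ of subsets of $\mathbb S^n$, whose mutual distances are the sides of $T$. Informally, our results are the following.

**The three-set inequality (Theorems 1.3 and 1.4):** *Three sets that are at least as far apart as the members of a standard triple cannot all be larger than them. Standard triples of equilateral triangles realize all admissible measures, and so they compute the separation distance.*

**Thick walls (Theorem 1.5):** *In $\mathbb R^n$, a standard triple encloses and separates two given volumes by walls of thickness $D$ using the least volume of wall.*

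**Example 1.1 (Equal measures).** Let $0<D<2\pi/3$. Among three subsets of $\mathbb S^n$ at mutual distance at least $D$, one has measure at most that of
$$
\Big\{x\in\mathbb S^n:\ \tfrac{\sqrt3}{2}\,x_1-\tfrac12\,|x_2|\ge\sin(D/2)\Big\}.
$$
This set and its rotations by $\pm2\pi/3$ in the $(x_1,x_2)$-plane show that the bound is attained. If $\kappa_n(D)$ denotes its normalized measure, then
$$
\lim_{n\to\infty}\kappa_n(D)^{2/n}=1-\tfrac43\sin^2(D/2).
$$
The two-set theorem only gives the rate $1-\sin^2(D/2)$.

**Example 1.2 (Ricci curvature is not enough).** Scale the Fubini–Study metric of $\mathbb{CP}^2$ so that $\mathrm{Ric}=3$, as on $\mathbb S^4$. The three coordinate points are then at mutual distance $\pi/\sqrt2>2\pi/3$. Hence, for small $\kappa$,
$$
\mathrm{Sep}(\mathbb{CP}^2;\kappa,\kappa,\kappa)>2\pi/3\ge\mathrm{Sep}(\mathbb S^4;\kappa,\kappa,\kappa).
$$
So the three-set inequality cannot be deduced from inequalities that use only the Ricci bound, such as the Lévy–Gromov inequality or its version for clusters.

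### 1.2. Statements of the results

Throughout, $n\ge2$, $\nu$ is the normalized volume of $\mathbb S^n\subset\mathbb R^{n+1}$, $d$ is geodesic distance, and $\{i,j,k\}=\{1,2,3\}$.

**Standard triples:** Identify $\mathbb R^3$ with the span of $e_1,e_2,e_3$, and let
$$
H=\{x\in\mathbb S^n\cap\mathbb R^3:\ x_3>0\}.
$$
Let $\mathcal T$ be the set of triangles $T=(v_1,v_2,v_3)\in H^3$ with linearly independent vertices. We write $\sigma_{ij}=d(v_i,v_j)$ for the sides of $T$, $\alpha_i\in(0,\pi)$ for its angle at $v_i$, and $\rho_i=v_i\cdot e_3$ for the height of $v_i$. Set
$$
y_i=\frac{v_i}{\rho_i},\qquad c_{ij}=\frac{y_i-y_j}{|y_i-y_j|},\qquad r_{ij}=d(c_{ij},v_i).
$$
Thus $c_{ij}=-c_{ji}$ is the point where the side from $v_j$ to $v_i$, prolonged beyond $v_i$, meets the equator of $H$. Along this great circle, the height is proportional to the sine of the distance from $c_{ij}$. Therefore
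$$
r_{ij}+\sigma_{ij}+r_{ji}=\pi,\qquad \cot r_{ij}=\frac{\rho_j/\rho_i-\cos\sigma_{ij}}{\sin\sigma_{ij}}. \tag{1.1}
$$
The cap of center $c_{ij}$ and radius $r_{ij}$ is
$$
B_{ij}=\{x\in\mathbb S^n:\ (x-v_i)\cdot c_{ij}\ge0\}.
$$
The **standard triple** of $T$, and its measures, are
$$
C_i=B_{ij}\cap B_{ik},\qquad q_i(T)=\nu(C_i).
$$
Since $v_i\in C_i$ and $\operatorname{dist}(B_{ij},B_{ji})=\sigma_{ij}$, we have $\operatorname{dist}(C_i,C_j)=\sigma_{ij}$. Example 1.1 corresponds to an equilateral triangle centered at $e_3$.

**Sharp concentration:** Our main theorem allows the three distances to be different.

**Theorem 1.3 (Three-set inequality).** *Let $M$ be a closed connected $n$-manifold with sectional curvature at least $1$, and let $T\in\mathcal T$. If $A_1,A_2,A_3\subset M$ are Borel sets with $\operatorname{dist}(A_i,A_j)\ge\sigma_{ij}$ for all $i\neq j$, then*
$$
\mu(A_i)\le q_i(T)\qquad\text{for at least one } i.
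$$

**Theorem 1.4 (Separation distance).** *Let $\kappa_1,\kappa_2,\kappa_3>0$ satisfy $\sum\kappa_i<1$. There is an equilateral triangle $T\in\mathcal T$ with $q_i(T)=\kappa_i$ for every $i$. If $D$ is its side, then for every $M$ as in Theorem 1.3,*
$$
\mathrm{Sep}(M;\kappa_1,\kappa_2,\kappa_3)\le\mathrm{Sep}(\mathbb S^n;\kappa_1,\kappa_2,\kappa_3)=D.
$$

**Double bubbles with thick walls:** Consider a nondegenerate triangle $(v_1,v_2,v_3)$ in the half-plane $\{x_2>0,\ x_3=\dots=x_n=0\}$ of $\mathbb R^n$. Assume that its heights $\rho_i=v_i\cdot e_2$ satisfy $\rho_3>\max\{\rho_1,\rho_2\}$.

Take the sphere through $v_i$ centered at the point where the line $v_iv_j$ meets the $x_1$-axis. If the line is parallel to the axis, take the hyperplane through $v_i$ orthogonal to it. Let $B_{ij}$ be the closed side of this hypersurface that does not contain $v_j$, and let $C_i=B_{ij}\cap B_{ik}$. Then $C_1$ and $C_2$ are bounded, and $\mathbb R^n\setminus C_3$ is a union of two balls. We denote by $U_s(A)$ the open $s$-neighborhood of a set $A$.

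**Theorem 1.5 (Thick double bubbles).** *For all $D,w_1,w_2>0$ there is an equilateral triangle as above, of side $D$, with $|C_1|=w_1$ and $|C_2|=w_2$. If $A_1,A_2\subset\mathbb R^n$ are bounded Borel sets with $|A_i|\ge w_i$ and $\operatorname{dist}(A_1,A_2)\ge D$, then*
$$
|U_D(A_1\cup A_2)|\ge|\mathbb R^n\setminus C_3|=|U_D(C_1\cup C_2)|.
$$

**Remark 1.6.** We do not prove uniqueness of the optimal sets, and we do not treat four or more sets. The restriction to three is essential in Lemma 2.3, where degenerate triangles are reduced to the two-set theorem.

**Proofs:** Assuming that Theorem 1.3 fails, we maximize a smoothed measure of its failure over the sets and the triangle together. Each gap is encoded by its own $1$-Lipschitz function, so no regularity theory is needed. At a maximum, these functions are Kantorovich potentials, and the six smoothed faces of the sets have exactly the areas of the six faces of the standard triple. We then move the faces of both configurations at the same constant speeds. The first variations agree, while the second variations, summed over three motions, increase the failure.

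Two ingredients have precedents. Milman and Neeman [13] sum second variations over piecewise constant speeds so that junction terms cancel, and compare with a model by a maximum principle. Lemma 2.4 is an integrated form of the two-point argument of Andrews and Clutterbuck [1], with different weights at the two endpoints as in Kuwada [10].

## 2. Variations of standard triples, degenerate triangles and a two-point inequality

After recalling three classical theorems in Section 2.1, we compute the variations of standard triples in Section 2.2. Section 2.3 rules out degenerate triangles, and Section 2.4 proves the two-point inequality.

### 2.1. Notation and classical results

We put $m=n-1$. For $r\in[0,\pi]$, $V(r)$ is the $\nu$-measure of a cap of radius $r$, so that $V(r)+V(\pi-r)=1$. For $R>1$ we set
$$
\mathcal T_R=\{T\in\mathcal T:\ \max_i\rho_i\le R\min_i\rho_i\}.
$$

*Lévy–Gromov inequality* [7, Appendix C]. If $\mathrm{Ric}_M\ge m$ and $\mu(A)\ge V(r)>0$, then $\mu(U_s(A))\ge V(\min\{r+s,\pi\})$ for all $s>0$.

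*Toponogov's theorem* [2, Chapter 2]. Let $M$ have sectional curvature greater than $K>0$. Then $\operatorname{diam}M<\pi/\sqrt K$, and every triple of points has perimeter at most $2\pi/\sqrt K$. If two minimizing geodesics of lengths $a,b$ leave a point at angle $\alpha$, their endpoints are at distance at most $d_K(a,b,\alpha)$, the corresponding distance on the sphere of curvature $K$. For $0<a,b<\pi/\sqrt K$, the function $d_K$ is increasing in $\alpha$, and it is strictly decreasing in $K$ when $0<\alpha<\pi$.

*Kantorovich–Rubinstein duality* [16, Theorem 1.14]. Let $\mu_0,\mu_1$ be probability measures on $M$, and let $g$ maximize $\int g\,d(\mu_0-\mu_1)$ among $1$-Lipschitz functions. Then there is a coupling of $\mu_0$ and $\mu_1$ on whose support $g(x)-g(y)=d(x,y)$.

### 2.2. Variations of standard triples

The spheres $\partial B_{ij}$ and $\partial B_{ik}$ meet transversally, and their outer normals form the angle $\alpha_i$. In particular $q_i$ is smooth on $\mathcal T$. The normalized area of the face of $C_i$ that looks towards $C_j$ is
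$$
F_{ij}=\mathcal H^m(\partial B_{ij}\cap B_{ik})/\mathcal H^n(\mathbb S^n).
$$

**Lemma 2.1 (First variation).** *Let $T\in\mathcal T$.*

*(i) The numbers $a_{ij}=\rho_i^{-m}F_{ij}$ are positive and satisfy $a_{ij}=a_{ji}$.*

*(ii) Along every smooth curve in $\mathcal T$,*
$$
\sum_i\rho_i^{-m}\dot q_i=-\sum_{i<j}a_{ij}\dot\sigma_{ij}.
$$

*(iii) There are numbers $b_{ij}=b_{ji}>0$ with the following property. For every $z\in\mathbb R^3$ there is a curve through $T$, with constant sides, such that at $T$*
$$
\frac{d}{dt}\log\frac{\rho_i}{\rho_j}=z_i-z_j,\qquad \dot q_i=\rho_i^m\sum_{j\ne i}b_{ij}(z_i-z_j).
$$

*Proof.* Fix $i\ne j$ and write $c=c_{ij}$. We use polar coordinates $x=\cos s\;c+\sin s\;\omega$, where $\omega$ is a unit vector orthogonal to $c$. Let $\eta\in\operatorname{span}(e_1,e_2)$ be the unit vector with $\eta\cdot c=0$ and $\eta\cdot c_{ik}>0$. Since $y_i-y_j$ is parallel to $c$, we also have $\eta\cdot c_{jk}>0$.

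The vertices $v_i,v_j$ have the same angular coordinate $\omega_0=\cos\beta\;\eta+\sin\beta\;e_3$, with $\beta\in(0,\pi)$. Hence
$$
\rho_i=\sin\beta\,\sin r_{ij},\qquad\rho_j=\sin\beta\,\sin r_{ji}. \tag{2.1}
$$
For $x\in\partial B_{ij}$,
$$
(x-v_i)\cdot c_{ik}=\sin r_{ij}\,(\eta\cdot c_{ik})\,(\omega\cdot\eta-\cos\beta),
$$
and the same formula holds with $i$ and $j$ exchanged. So the two opposite faces lie in $\{s=r_{ij}\}$ and $\{s=\pi-r_{ji}\}$, over the same set of directions $\Omega=\{\omega\cdot\eta\ge\cos\beta\}$. Together with (2.1), this proves (i).

Along a curve of triangles, $c$ stays on the equator of $H$, so $\dot c=\tau\eta$ for some $\tau\in\mathbb R$. The outer normal speeds of the two faces are $\dot r_{ij}+\tau\,\omega\cdot\eta$ and $\dot r_{ji}-\tau\,\omega\cdot\eta$. Let $\theta\in(-1,1)$ be the mean of $\omega\cdot\eta$ over $\Omega$. The mean speeds are then
$$
\xi_{ij}=\dot r_{ij}+\tau\theta,\qquad \xi_{ji}=\dot r_{ji}-\tau\theta.
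$$
Doing this for every pair and using (1.1), we find
$$
\dot q_i=\rho_i^m\sum_{j\ne i}a_{ij}\xi_{ij},\qquad \xi_{ij}+\xi_{ji}=-\dot\sigma_{ij}. \tag{2.2}
$$
This proves (ii).

For (iii), the $y_i$ are affinely independent points of the plane $\{x_3=1\}$. So there is $u\in\operatorname{span}(e_1,e_2)$ with $u\cdot(y_i-y_j)=z_i-z_j$ for all $i,j$. Rotate $T$ with the velocity field $x\mapsto(u\cdot x)e_3-x_3u$. The sides are constant, and $\dot\rho_i/\rho_i=u\cdot y_i$.

The velocity of $c$ is that of the rotation plus a sliding along the great circle:
$$
\dot c=(u\cdot c)\,e_3-\dot r_{ij}\,\omega_0.
$$
Since $\dot c=\tau\eta$, we get $\dot r_{ij}=(u\cdot c)/\sin\beta$ and $\tau=-\dot r_{ij}\cos\beta$. Thus
$$
\xi_{ij}=-\xi_{ji}=\frac{1-\theta\cos\beta}{|y_i-y_j|\,\sin\beta}\,(z_i-z_j).
$$
The coefficient is positive, and (iii) follows from (2.2). ∎

Let $Q_i(s,s')$ be the measure of the intersection of the caps with centers $c_{ij},c_{ik}$ and radii $r_{ij}+s$, $r_{ik}+s'$. For a function $P(s,s')$ that is smooth near the origin, set
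$$
\mathcal L_iP=\big(\partial_s^2P+2\cos\alpha_i\,\partial_s\partial_{s'}P+\partial_{s'}^2P\big)(0,0).
$$

**Lemma 2.2 (Shears).** *We have $\nabla Q_i(0,0)=(F_{ij},F_{ik})$ and*
$$
\sum_i\rho_i^{2-m}\mathcal L_iQ_i=m\sum_{i<j}a_{ij}\big(\rho_i^2\cot r_{ij}+\rho_j^2\cot r_{ji}\big). \tag{2.3}
$$
*Moreover, for $Z\in\{e_1,e_2,e_3\}$, the triangles $T^Z(t)$ with vertices $(v_i+t\rho_iZ)/|v_i+t\rho_iZ|$ have the same centers $c_{ij}$ as $T$ for small $|t|$. At $t=0$ they satisfy*
$$
\sum_Z\dot r_{ij}^2=\rho_i^2,\qquad\sum_Z\dot r_{ij}\,\dot r_{ik}=\rho_i^2\cos\alpha_i. \tag{2.4}
$$

*Proof.* The derivative $\partial_sQ_i$ is the normalized area of the first face. Move the two faces with normal speeds $\dot s,\dot s'$. Their common boundary then moves with speed $(\dot s'-\dot s\cos\alpha_i)/\sin\alpha_i$ in the direction of the outer conormal of the first face. If $E_i$ is the normalized $(n-2)$-measure of this boundary, then at the origin
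$$
\partial_s^2Q_i=mF_{ij}\cot r_{ij}-E_i\cot\alpha_i,\qquad\partial_s\partial_{s'}Q_i=\frac{E_i}{\sin\alpha_i}.
$$
The terms containing $E_i$ cancel in $\mathcal L_iQ_i$, which therefore equals $m(F_{ij}\cot r_{ij}+F_{ik}\cot r_{ik})$. Lemma 2.1(i) now gives (2.3).

Along $T^Z(t)$ we have $y_i(t)=(y_i+tZ)/(1+tZ\cdot e_3)$, so the $c_{ij}$ are constant. Consequently $\dot r_{ij}=\rho_i\,Z\cdot t_{ij}$, where $t_{ij}$ is the unit tangent at $v_i$ pointing to $v_j$. Since $t_{ij}\cdot t_{ik}=\cos\alpha_i$, we obtain (2.4). ∎

### 2.3. Degenerate triangles

Every sequence $T^h\in\mathcal T$ has a subsequence along which the vertices and the centers converge. The caps then converge in measure to caps $B_{ij}$, possibly of radius $0$ or $\pi$, and $q_i(T^h)\to\nu(B_{ij}\cap B_{ik})$. We observe that
$$
\text{if all sides of }T^h\text{ tend to }0,\text{ then }\sum_iq_i(T^h)\to1. \tag{2.5}
$$
Indeed, let $v$ be the common limit of the vertices, and let $x\in\mathbb S^n$. An index $i$ maximizing $(x-v)\cdot y_i^h$ satisfies $(x-v)\cdot c^h_{ij}\ge0$ for both $j\ne i$. Some index does so for infinitely many $h$, so the three limit sets cover $\mathbb S^n$. On the other hand $\sum_i q_i\le 1$, because the members of a standard triple are disjoint.

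**Lemma 2.3 (Compactness of violated triangles).** *Let $M$ have sectional curvature greater than $K>1$, and let $R>1$, $\varepsilon>0$. Let $\mathcal K$ be the set of $T\in\mathcal T_R$ for which there are Borel sets $A_i\subset M$ with*
$$
\operatorname{dist}(A_i,A_j)\ge\sigma_{ij},\qquad\mu(A_i)\ge q_i(T)+\varepsilon\qquad\text{for all }i\neq j.
$$
*Then $\mathcal K$ has compact closure in $\mathcal T$.*

*Proof.* Take $T^h\in\mathcal K$, with associated sets $A_i^h$. Passing to a subsequence, we assume that the vertices, the centers, the ratios $\rho_i/\rho_j$ and the measures $\mu(A_i^h)$ converge. Limits are written without the index $h$, and $p_i=\lim\mu(A_i^h)\ge q_i+\varepsilon$. Since only their ratios enter (1.1), the symbols $\rho_i$ in the formulas below denote positive numbers having the limit ratios.

If the limit vertices are linearly independent, they are not all on the equator. The bound on the ratios then puts all of them in $H$, as desired. So we assume that they lie on a great circle, and look for a contradiction.

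By Toponogov's theorem, $\sigma_{ij}<\pi$ and $\sigma_{12}+\sigma_{23}+\sigma_{13}<2\pi$. If $\sigma_{ij}>0$, then (1.1) holds in the limit, and $c_{ij}$ lies on the prolongation of the side from $v_j$ to $v_i$. In that case the Lévy–Gromov inequality shows that
$$
q_i=V(r_{ij})\ \text{ and }\ q_j=V(r_{ji})\quad\text{cannot both hold.} \tag{2.6}
$$
Otherwise, for large $h$, the sets $A_j^h$ and $U_{\sigma_{ij}^h}(A_i^h)$ would be disjoint with total measure greater than $1$.

*Case one: $v_1=v_2=v_3$.* By (2.5), $\sum p_i\ge1+3\varepsilon$. This is impossible, since the sets $A_i^h$ are disjoint.

*Case two: $v_1=v_2\ne v_3$.* Suppose first that $\rho_1=\rho_2$. Then $B_{13}=B_{23}$ and $B_{31}=B_{32}$, while $B_{12}\cup B_{21}=\mathbb S^n$. Hence $q_1+q_2\ge V(r_{13})$ and $q_3=V(r_{31})$. The argument for (2.6), applied to $A_1^h\cup A_2^h$ and $A_3^h$, gives a contradiction.

Otherwise we may assume $\rho_1<\rho_2$. By (1.1), $r_{21}=\pi$ and $r_{32}<r_{31}$. Thus $B_{21}=\mathbb S^n$ and $B_{32}\subset B_{31}$. This gives $q_2=V(r_{23})$ and $q_3=V(r_{32})$, against (2.6).

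*Case three: the vertices are distinct.* Since the perimeter is less than $2\pi$, we can label them so that $\sigma_{13}=\sigma_{12}+\sigma_{23}$. The caps $B_{12},B_{13}$ are internally tangent at $v_1$, and hence nested. The same holds for $B_{31},B_{32}$. By (1.1), both $\cot r_{12}-\cot r_{13}$ and $\cot r_{32}-\cot r_{31}$ have the sign of
$$
\rho_2\sin\sigma_{13}-\rho_1\sin\sigma_{23}-\rho_3\sin\sigma_{12}.
$$
If this number is nonpositive, then $q_1=V(r_{13})$ and $q_3=V(r_{31})$, against (2.6).

If it is positive, then $q_1=V(r_{12})$ and $q_3=V(r_{32})$. The three sets
$$
U_{\sigma_{12}^h}(A_1^h),\qquad A_2^h,\qquad U_{\sigma_{13}^h-\sigma_{12}^h}(A_3^h)
$$
are pairwise disjoint. So the Lévy–Gromov inequality yields
$$
p_2\le1-V(r_{12}+\sigma_{12})-V(r_{32}+\sigma_{23})=V(r_{21})+V(r_{23})-1\le q_2,
$$
which is again a contradiction. ∎

### 2.4. A two-point inequality

**Lemma 2.4.** *Assume $\mathrm{Ric}_M\ge mK>0$. Let $f_0,f_1$ be Lipschitz probability densities on $M$, let $g$ be $1$-Lipschitz, and let $\sigma>0$. Suppose that $f_0\mu$ and $f_1\mu$ have a coupling on whose support*
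$$
g(x)-g(y)=d(x,y)\ge\sigma.
$$
*Then, for every smooth $\varphi:[0,\sigma]\to\mathbb R$,*
$$
\varphi(0)^2\!\int\nabla f_0\cdot\nabla g\,d\mu-\varphi(\sigma)^2\!\int\nabla f_1\cdot\nabla g\,d\mu\ \ge\ m\int_0^\sigma\big(K\varphi^2-\varphi'^2\big).
$$

*Proof.* Let $S_tg(x)$ be the mean of $g(\exp_x(tw))$ over unit vectors $w\in T_xM$. Under the normalized Liouville measure, the law of the pair $(x,x')=(x,\exp_x(tw))$ is symmetric. Hence, for Lipschitz $f$,
$$
\begin{aligned}
\int f\,(S_tg-g)\,d\mu&=-\tfrac12\,\mathbb E\big[(f(x')-f(x))(g(x')-g(x))\big]\\
&=-\frac{t^2}{2n}\int\nabla f\cdot\nabla g\,d\mu+o(t^2),
\end{aligned} \tag{2.7}
$$
by Rademacher's theorem and dominated convergence.

Let $(x,y)$ be in the support of the coupling, and let $\gamma:[0,\ell]\to M$ be a unit speed minimizing geodesic from $x$ to $y$. Put $\varphi_\ell(s)=\varphi(\sigma s/\ell)$. For a parallel unit field $w$ along $\gamma$, the curve $s\mapsto\exp_{\gamma(s)}(t\varphi_\ell(s)w(s))$ has length
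$$
\ell+t\,(\varphi(\sigma)-\varphi(0))\,w\cdot\gamma'+\frac{t^2}2\int_0^\ell\Big(\varphi_\ell'^2|w^\perp|^2-\varphi_\ell^2\,\mathrm{Rm}(w,\gamma',\gamma',w)\Big)+O(t^3).
$$
The error is uniform, because $M$ is compact and $\ell\ge\sigma$. The difference of the values of $g$ at the endpoints of this curve is at most its length, with equality at $t=0$. Averaging over $w$, we get
$$
(S_{t\varphi(0)}g-g)(x)-(S_{t\varphi(\sigma)}g-g)(y)\le\frac{mt^2}{2n}\int_0^\sigma\Big(\frac\sigma\ell\,\varphi'^2-K\,\frac\ell\sigma\,\varphi^2\Big)+O(t^3).
$$
Since $\ell\ge\sigma$, the integral is at most $\int_0^\sigma(\varphi'^2-K\varphi^2)$. We integrate against the coupling and conclude by (2.7). ∎

## 3. The three-set inequality: Proof of Theorem 1.3

Step one turns a counterexample into a maximization problem. Steps two and three derive the first order conditions in the triangle and in the Lipschitz functions. Step four bounds from below the second variation of the competing sets, and step five reaches the contradiction.

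*Proof of Theorem 1.3.* *Step one: a maximal counterexample.* Suppose that $T_0\in\mathcal T$ and $A_1,A_2,A_3$ satisfy the distance constraints, and that $\mu(A_i)>q_i(T_0)$ for every $i$. The map $T\mapsto(\sigma_{12},\sigma_{23},\sigma_{13})$ is a submersion on $\mathcal T$, because the vertices are linearly independent. We can therefore shorten all sides of $T_0$ slightly while keeping these strict inequalities. We then scale down the metric of $M$ slightly.

After these changes, the sectional curvature of $M$ exceeds some $K>1$, and $\operatorname{dist}(A_i,A_j)>\sigma_{ij}(T_0)$. Set
$$
\varepsilon=\prod_i\big(\mu(A_i)-q_i(T_0)\big)\in(0,1).
$$
Choose $R$ with $T_0\in\mathcal T_R$ and $R^{m/2}>1/\varepsilon$, and let $\mathcal K$ be as in Lemma 2.3. On the compact set $\overline{\mathcal K}$ we have $\sigma_{ij}\le\operatorname{diam}M<\pi/\sqrt K$ and
$$
d_K(\sigma_{ij},\sigma_{ik},\alpha_i)<d_1(\sigma_{ij},\sigma_{ik},\alpha_i)=\sigma_{jk}.
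$$
So we can fix $\delta>0$ such that $\operatorname{dist}(A_i,A_j)\ge\sigma_{ij}(T_0)+2\delta$ and
$$
d_K(\sigma_{ij}+s,\sigma_{ik}+s',\alpha_i)<\sigma_{jk}\qquad\text{for all }T\in\mathcal K,\ \ s,s'\in[0,2\delta]. \tag{3.1}
$$

Let $\chi:\mathbb R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,0]$, $\chi'>0$ on $(0,\delta)$, and $\chi=1$ on $[\delta,\infty)$. Given $T\in\mathcal T_R$ and $1$-Lipschitz functions $g_{ij}=-g_{ji}$ on $M$, define
$$
h_{ij}=g_{ij}-\frac{\sigma_{ij}}2,\qquad p_i=\int\chi(h_{ij})\,\chi(h_{ik})\,d\mu.
$$
Since $g_{ij}$ is $1$-Lipschitz,
$$
h_{ij}(x)\ge0\ \text{ and }\ h_{ji}(y)\ge0\qquad\text{imply}\qquad d(x,y)\ge\sigma_{ij}. \tag{3.2}
$$
We maximize
$$
J(T,g)=\prod_i\big(p_i-q_i(T)\big)
$$
over the pairs $(T,g)$ for which the three factors are positive.

Take $T=T_0$ and $g_{ij}=\sigma_{ij}/2+\delta-\operatorname{dist}(\cdot,A_i)$ for $i<j$. Then $p_i\ge\mu(A_i)$, so this pair has $J\ge\varepsilon$. Conversely, if $J(T,g)\ge\varepsilon$, then each factor is at least $\varepsilon$. By (3.2), the sets $\{h_{ij}>0,\ h_{ik}>0\}$ then show that $T\in\mathcal K$. Moreover, each $g_{ij}$ takes both signs, so $|g_{ij}|\le\operatorname{diam}M$.

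By Lemma 2.3 and the Arzelà–Ascoli theorem, $J$ attains its maximum. From now on $(T,g)$ is a maximizer, and
$$
\lambda_i=\frac1{p_i-q_i}\in[1,1/\varepsilon].
$$

*Step two: rotating the triangle.* We claim that $\max\rho_i<R\min\rho_i$, and that for some $\Lambda>0$,
$$
\lambda_i=\Lambda\,\rho_i^{-m}\qquad\text{for }i=1,2,3. \tag{3.3}
$$
Keep $g$ fixed and move $T$ along a curve given by Lemma 2.1(iii). The $p_i$ do not change, and so
$$
\frac d{dt}\log J=-\sum_{i<j}b_{ij}\,(\lambda_i\rho_i^m-\lambda_j\rho_j^m)(z_i-z_j). \tag{3.4}
$$
Suppose that $\max\rho_i=R\min\rho_i$. Then there is a nonempty proper set $I$ of indices such that $\rho_j\ge\sqrt R\,\rho_i$ whenever $i\in I$ and $j\notin I$. Take $z=1_I$. The ratios $\rho_j/\rho_i$ for such pairs strictly decrease, while ratios within $I$ or within its complement start at values at most $\sqrt R$. The curve therefore stays in $\mathcal T_R$ for small $t>0$. Since $R^{m/2}>1/\varepsilon$, the derivative (3.4) is positive, which contradicts maximality.

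Thus $T$ is interior to $\mathcal T_R$, and (3.4) vanishes for every $z$. The choice $z_i=\lambda_i\rho_i^m$ gives (3.3).

*Step three: faces and transport.* Define the Lipschitz functions
$$
f_{ij}=\chi'(h_{ij})\,\chi(h_{ik})\ge0.
$$
Adding a constant to $g_{ij}$, and subtracting it from $g_{ji}$, shows that $\lambda_i\int f_{ij}\,d\mu=\lambda_j\int f_{ji}\,d\mu$.

Next, vary $T$ arbitrarily with $g$ fixed. Stationarity, (3.3) and Lemma 2.1(ii) give
$$
-\sum_{i<j}\dot\sigma_{ij}\,\lambda_i\int f_{ij}\,d\mu=\sum_i\lambda_i\dot p_i=\sum_i\lambda_i\dot q_i=-\Lambda\sum_{i<j}a_{ij}\dot\sigma_{ij}.
$$
The $\dot\sigma_{ij}$ are arbitrary, so
$$
\int f_{ij}\,d\mu=F_{ij}\qquad\text{for all }i\ne j. \tag{3.5}
$$

Finally, replace $g_{ij}$ by $(1-t)g_{ij}+t\tilde g$, where $\tilde g$ is $1$-Lipschitz and $t\ge0$, and change $g_{ji}$ accordingly. Since $\lambda_iF_{ij}=\lambda_jF_{ji}$, maximality gives
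$$
\int(\tilde g-g_{ij})\Big(\frac{f_{ij}}{F_{ij}}-\frac{f_{ji}}{F_{ji}}\Big)\,d\mu\le0.
$$
By Kantorovich–Rubinstein duality, there is a coupling $\pi_{ij}$ of $f_{ij}\mu/F_{ij}$ and $f_{ji}\mu/F_{ji}$ such that
$$
d(x,y)=g_{ij}(x)-g_{ij}(y)\in[\sigma_{ij},\sigma_{ij}+2\delta]\qquad\text{on }\operatorname{spt}\pi_{ij}. \tag{3.6}
$$
The stated range follows from $0\le h_{ij}\le\delta$ on $\operatorname{spt}f_{ij}$.

*Step four: the second variation of the competing sets.* Define
$$
P_i(s,s')=\int\chi(h_{ij}+s)\,\chi(h_{ik}+s')\,d\mu.
$$
We claim that
$$
\sum_i\rho_i^{2-m}\,\mathcal L_iP_i>\sum_i\rho_i^{2-m}\,\mathcal L_iQ_i. \tag{3.7}
$$

Since $M$ is compact, every $x\in\operatorname{spt}f_{ij}$ has a partner $y\in\operatorname{spt}f_{ji}$ satisfying (3.6). Along a minimizing geodesic from $x$ to $y$, the function $g_{ij}$ decreases at unit rate. If $g_{ij}$ is differentiable at $x$, the initial velocity of this geodesic must then be $-\nabla g_{ij}(x)$. In particular,
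$$
|\nabla g_{ij}|=1\qquad\text{a.e. on }\operatorname{spt}f_{ij}. \tag{3.8}
$$

Now let $x\in\operatorname{spt}f_{ij}\cap\operatorname{spt}f_{ik}$ be a point of differentiability of $g_{ij}$ and $g_{ik}$, with partners $y\in\operatorname{spt}f_{ji}$ and $y'\in\operatorname{spt}f_{ki}$. We have $h_{jk}(y)\ge0$ and $h_{kj}(y')\ge0$, so $d(y,y')\ge\sigma_{jk}$ by (3.2). If the geodesics from $x$ to $y$ and to $y'$ formed an angle at most $\alpha_i$, then Toponogov's theorem, (3.6) and (3.1) would give $d(y,y')<\sigma_{jk}$. Hence
$$
\nabla g_{ij}\cdot\nabla g_{ik}\le\cos\alpha_i\qquad\text{a.e. on }\operatorname{spt}f_{ij}\cap\operatorname{spt}f_{ik}. \tag{3.9}
$$

The function $\chi''(h_{ij})\chi(h_{ik})$ vanishes outside $\operatorname{spt}f_{ij}$. The function $\chi'(h_{ij})\chi'(h_{ik})$ is nonnegative and vanishes outside $\operatorname{spt}f_{ij}\cap\operatorname{spt}f_{ik}$. So the chain rule, (3.8) and (3.9) give, almost everywhere,
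$$
\nabla f_{ij}\cdot\nabla g_{ij}\le\chi''(h_{ij})\chi(h_{ik})+\cos\alpha_i\,\chi'(h_{ij})\chi'(h_{ik}).
$$
We add the same inequality with $j$ and $k$ exchanged, and integrate:
$$
\mathcal L_iP_i\ge\sum_{j\ne i}\int\nabla f_{ij}\cdot\nabla g_{ij}\,d\mu. \tag{3.10}
$$

Let $\varphi:[0,\sigma_{ij}]\to(0,1]$ be the height along the side of $T$ from $v_i$ to $v_j$. In the notation of (2.1), $\varphi(s)=\sin\beta\,\sin(r_{ij}+s)$. Since $\varphi''=-\varphi$,
$$
\int_0^{\sigma_{ij}}(\varphi^2-\varphi'^2)=-\big[\varphi\varphi'\big]_0^{\sigma_{ij}}=\rho_i^2\cot r_{ij}+\rho_j^2\cot r_{ji}.
$$
Apply Lemma 2.4 with this $\varphi$, the coupling $\pi_{ij}$, and $g=g_{ij}=-g_{ji}$. Multiplying by $a_{ij}=\rho_i^{-m}F_{ij}=\rho_j^{-m}F_{ji}$ and using $K>1$, we find
$$
\rho_i^{2-m}\!\int\nabla f_{ij}\cdot\nabla g_{ij}\,d\mu+\rho_j^{2-m}\!\int\nabla f_{ji}\cdot\nabla g_{ji}\,d\mu>m\,a_{ij}\big(\rho_i^2\cot r_{ij}+\rho_j^2\cot r_{ji}\big).
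$$
Summing over $i<j$, and using (3.10) and (2.3), proves (3.7).

*Step five: shearing.* Let $T^Z(t)$ be as in Lemma 2.2, and write $\Delta_{ij}(t)=r_{ij}(t)-r_{ij}(0)$. By step two, $T^Z(t)\in\mathcal T_R$ for small $|t|$. We pair this triangle with the functions
$$
g_{ij}(t)=g_{ij}+\tfrac12\big(\Delta_{ij}(t)-\Delta_{ji}(t)\big),
$$
which are $1$-Lipschitz and antisymmetric in $i,j$. By (1.1), $h_{ij}(t)=h_{ij}+\Delta_{ij}(t)$. Since the centers of the caps do not move,
$$
p_i(t)-q_i(t)=(P_i-Q_i)\big(\Delta_{ij}(t),\Delta_{ik}(t)\big).
$$
By (3.5) and Lemma 2.2, $\nabla(P_i-Q_i)(0,0)=0$. Therefore each $p_i-q_i$ has zero first derivative at $t=0$, and its second derivative is the Hessian of $P_i-Q_i$ evaluated on $(\dot r_{ij},\dot r_{ik})$. From (2.4), (3.3) and (3.7) we conclude that
$$
\sum_Z\frac{d^2}{dt^2}\Big|_{t=0}\log J=\Lambda\sum_i\rho_i^{2-m}\,\mathcal L_i(P_i-Q_i)>0.
$$
At a maximum, every term on the left is nonpositive. This contradiction proves the theorem. ∎

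## 4. The separation distance: Proof of Theorem 1.4

*Proof of Theorem 1.4.* *Step one: the equilateral family.* Let $D\in(0,2\pi/3)$ and $z\in\mathbb R^3$. Three unit vectors $v_i\in\mathbb R^3$ at mutual distance $D$ are linearly independent. So there is a unique unit vector $e$ such that $(e\cdot v_i)_i$ is a positive multiple of $(\exp z_i)_i$. Rotating $e$ to $e_3$, we obtain an equilateral triangle in $\mathcal T$, whose measures $q_i(D,z)$ are continuous in $(D,z)$. They have three properties.

(a) As $D\to0$, $\sum q_i\to1$ uniformly in $z$. This is (2.5).

(b) As $D\to2\pi/3$, $q_i\to0$ uniformly in $z$. Indeed, $x\in C_i$ implies $x\cdot(v_j+v_k)\le2\cos D$, while $|v_j+v_k|=2\cos(D/2)$ and $\cos D/\cos(D/2)\to-1$.

(c) If $R$ is large and $\rho_j\ge\sqrt R\,\rho_i$ for some $j$, then $q_i<\kappa_i$. Indeed, $q_i\le V(r_{ij})$, and $\cot r_{ij}\ge\sqrt R-1$ by (1.1).

*Step two: matching the measures.* Fix $R$ as in (c), and set
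$$
\mathcal P=\Big\{z\in\mathbb R^3:\ \sum z_i=0,\ \ \max z_i-\min z_i\le\log R\Big\}.
$$
By (a) and (b), there are $D_0<D_1$ such that, for every $z$, the sum $\sum(q_i-\kappa_i)$ is positive at $D_0$ and negative at $D_1$. On the compact convex set $X=[D_0,D_1]\times\mathcal P$, consider the continuous field
$$
G=\Big(\sum_i(q_i-\kappa_i),\ \kappa-q\Big)\in\mathbb R\times\mathbb R^3.
$$
Apply Brouwer's theorem to the map sending $x$ to the point of $X$ nearest to $x+G(x)$. We obtain $x=(D,z)\in X$ with
$$
G(x)\cdot(x'-x)\le0\qquad\text{for all }x'\in X.
$$
Varying $D$ shows that $\sum(q_i-\kappa_i)=0$.

If $z$ were on the relative boundary of $\mathcal P$, we could choose $I$ as in step two of the proof of Theorem 1.3. The vector $1_I$, minus its mean, points into $\mathcal P$. This would give $\sum_{i\in I}(\kappa_i-q_i)\le0$, against (c). So $z$ is interior, and $q=\kappa$.

*Step three: optimality.* The standard triple just found shows that $\mathrm{Sep}(\mathbb S^n;\kappa_1,\kappa_2,\kappa_3)\ge D$. Suppose that sets $A_i\subset M$ have $\mu(A_i)\ge\kappa_i$ and mutual distances greater than $D$. For small $s>0$, the sets $U_s(A_i)$ are still at mutual distance at least $D$. Since $M$ is connected, the open set $\{0<\operatorname{dist}(\cdot,A_i)<s\}$ is nonempty, so $\mu(U_s(A_i))>\kappa_i$ for every $i$. This contradicts Theorem 1.3. Hence $\mathrm{Sep}(M;\kappa_1,\kappa_2,\kappa_3)\le D$, and this applies in particular to $M=\mathbb S^n$. ∎

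## 5. Double bubbles with thick walls: Proof of Theorem 1.5

*Proof of Theorem 1.5.* *Step one: existence of the triangle.* The heights of an equilateral triangle of side $D$ satisfy $\sum_i(\rho_i-\bar\rho)^2=D^2/2$, where $\bar\rho$ is their mean, and all heights with this property occur. So, up to isometries preserving the half-plane, our triangles are parametrized by
$$
\zeta=(\rho_1/\rho_3,\ \rho_2/\rho_3)\in(0,1)^2.
$$
The volumes $|C_1|,|C_2|$ depend continuously on $\zeta$. The ball $B_{13}$ has radius $D\zeta_1/(1-\zeta_1)$. Hence $|C_1|\to0$ as $\zeta_1\to0$, uniformly in $\zeta_2$.

We claim that $|C_1|\to\infty$ as $\zeta_1\to1$, also uniformly. Along a subsequence, either $\rho_1\to\infty$ or $\rho_1$ stays bounded.

In the first case, the two hypersurfaces bounding $C_1$ have radii at least $\rho_1$ and meet at $v_1$ with interior angle $2\pi/3$. So $C_1$ contains a ball whose radius is comparable to $\rho_1$.

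In the second case, $\rho_3-\rho_1\to0$, and so $\rho_1-\rho_2\to\sqrt3D/2$. Then $B_{12}$ is the complement of a ball of bounded radius, while the radius of $B_{13}$ tends to infinity. This proves the claim.

The same statements hold for $C_2$ and $\zeta_2$. The Poincaré–Miranda theorem [4] now gives $\zeta$ with $|C_i|=w_i$ for $i=1,2$.

*Step two: the inequality.* Suppose that $W=U_D(A_1\cup A_2)$ satisfies $|W|<|\mathbb R^n\setminus C_3|$. Dilate $A_1,A_2,W$ by a factor slightly larger than $1$. We then have
$$
|A_1|>|C_1|,\qquad|A_2|>|C_2|,\qquad|W|<|\mathbb R^n\setminus C_3|, \tag{5.1}
$$
and the sets $A_1,A_2,\mathbb R^n\setminus W$ are at mutual distance greater than $D$.

For small $t>0$, let $\Psi_t(x)=\exp_{e_1}\big(t\sum_lx_le_{l+1}\big)\in\mathbb S^n$. On bounded sets, $\Psi_t$ multiplies distances by $t(1+o(1))$ and volumes by $t^n(1+o(1))$. It maps the vertices of our triangle to those of a triangle $T_t\in\mathcal T$.

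By (1.1), $t\cot r_{ij}(T_t)\to(\rho_j/\rho_i-1)/D$, which is the signed curvature of the Euclidean hypersurface $\partial B_{ij}$. The normals at the vertices converge as well. So the rescaled caps converge locally to the Euclidean regions $B_{ij}$. The caps with indices $13$ and $23$, and the complements of those with indices $31$ and $32$, lie within distance $O(t)$ of $e_1$. Writing $\omega=\mathcal H^n(\mathbb S^n)$, we deduce
$$
\omega\,t^{-n}q_i(T_t)\to|C_i|\quad(i=1,2),\qquad\omega\,t^{-n}\big(1-q_3(T_t)\big)\to|\mathbb R^n\setminus C_3|.
$$
By (5.1), the sets $\Psi_t(A_1)$, $\Psi_t(A_2)$ and $\mathbb S^n\setminus\Psi_t(W)$ contradict Theorem 1.3 for small $t$. This proves the inequality.

Finally, $\operatorname{dist}(C_i,C_j)=D$, so $U_D(C_1\cup C_2)\subset\mathbb R^n\setminus C_3$. Applying the inequality to $A_i=C_i$ shows that these two sets have the same volume. ∎
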